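\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\un}{\underline}
\newcommand{\head}[1]{\medskip\noindent{\sc #1:}}

\begin{document}

\title{Symbolic extensions for smooth maps in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $C^r$ self-map of a closed manifold, $r>1$, has a symbolic extension. The dimension is arbitrary, and the map may be non-invertible and have critical points. This settles the existence conjecture of Downarowicz and Newhouse. We also bound the failure of upper semicontinuity of the entropy linearly by that of the positive Lyapunov exponents.
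\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{symbolic extension} of a dynamical system is a two-sided subshift on finitely many symbols that has the system as a topological factor. Every $C^\infty$ map has one \cite{Buz,BFF}. In 2005, Downarowicz and Newhouse found $C^1$ diffeomorphisms that have none, and conjectured that this cannot happen in class $C^2$ \cite{DN}. The conjecture is now usually stated for $C^r$ maps with $r>1$. It has been proved in low dimension:
\begin{enumerate}[$\circ$]
\item Downarowicz and Maass, for maps of the interval and of the circle \cite{DM}.
\item Burguet, for $C^2$ surface diffeomorphisms \cite{Bur1} and then for $C^r$ surface maps \cite{Bur2}.
\item Burguet and Liao, for diffeomorphisms in dimension three \cite{BL}.
\end{enumerate}
Beyond these cases, the positive results that we know of assume additional structure, such as a dominated splitting.

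In this paper we prove the conjecture in every dimension. The main idea comes from another kind of symbolic dynamics, namely the countable Markov partitions that Araujo, Lima and Poletti built for non-invertible maps with singularities \cite{ALP}. We use a finite-time version of their coding to count orbits that stay close to each other.

We first list the consequences of the main result. Let $M$ be a closed Riemannian manifold of dimension $d$, let $f:M\to M$ be $C^r$ with $r>1$, and put
$$
\alpha=\min\{r-1,1\},\qquad R(f)=\lim_{n\to\infty}\tfrac1n\log^+\sup_x\|df^n_x\|.
$$
A factor of a two-sided subshift is surjective. If $f$ is not surjective then, as is customary, a symbolic extension of $f$ means one of its restriction to $\bigcap_{n\geq0}f^n(M)$.

\begin{theorem}\label{Thm-existence}
The map $f$ has a symbolic extension whose topological entropy is at most $h_{\rm top}(f)+50d^5R(f)/\alpha$.
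\end{theorem}

The conjecture has a quantitative refinement, which predicts the bound $h_{\rm top}(f)+dR(f)/(r-1)$ for the infimum of the entropies of symbolic extensions, see \cite{DN,Bur2}. We do not prove this refinement. For $1<r\leq2$ our error term is the predicted one times a factor that depends only on $d$, but it does not decrease further when $r>2$.

Let $\chi_1(x)\geq\cdots\geq\chi_d(x)\geq-\infty$ be the Lyapunov exponents. For an invariant probability measure $\mu$, set
\begin{equation}\label{def-Lambda}
\Lambda(\mu)=\int\sum_{i=1}^d(d+1-i)\,\chi_i^+\,d\mu .
\end{equation}
Throughout the paper, $C=50d^3/\alpha$.

\begin{theorem}\label{Thm-usc}
The function $\mu\mapsto h_\mu(f)+C\Lambda(\mu)$ is upper semicontinuous. In particular, if $\mu_n\to\mu$ and $\int\chi_i^+d\mu_n\to\int\chi_i^+d\mu$ for every $i$, then $\limsup h_{\mu_n}(f)\leq h_\mu(f)$.
\end{theorem}

An extension is \emph{principal} if every invariant measure has the same entropy as its projection.

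\begin{theorem}\label{Thm-principal}
If $\Lambda$ is continuous, then $f$ has a principal symbolic extension.
\end{theorem}

\subsection{Statement of main theorem}

Only the behavior of the map near an invariant set matters. Let $M$ be a smooth Riemannian manifold of dimension $d$ without boundary, not necessarily compact, and let $0<\alpha\leq1$. A map is $C^{1+\alpha}$ if it is $C^1$ and its derivative is locally $\alpha$--H\"older.

\head{Standing assumption} The set $X\subset M$ is compact and nonempty, $f$ is a $C^{1+\alpha}$ map from a neighborhood of $X$ to $M$, and $f(X)=X$.

\head{Extension entropy} If $\pi:(\Sigma,\sigma)\to(X,f)$ is a symbolic extension and $\mu$ is an $f$--invariant probability measure on $X$, let
$$
h^\pi_{\rm ext}(\mu)=\sup\{h_\nu(\sigma):\nu\text{ is a $\sigma$--invariant probability measure with }\pi_*\nu=\mu\}.
$$

\begin{theorem}[Main theorem]\label{Thm-main}
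Under the standing assumption, $(X,f)$ has a symbolic extension $\pi$ such that
$$
h^\pi_{\rm ext}(\mu)=h_\mu(f)+C\Lambda(\mu)
$$
for every $f$--invariant probability measure $\mu$ on $X$.
\end{theorem}

A composition of factor maps is a factor map, so we obtain an obstruction to smooth realization that holds in all dimensions at once.

\begin{corollary}
A system without symbolic extensions is not a factor of any $(X,f)$ as above. By \cite{DN}, this applies to $C^1$--generic non-Anosov area preserving diffeomorphisms of closed surfaces.
\end{corollary}

\subsection{Method of proof}

The coding of \cite{ALP} develops those of Sarig \cite{Sar} and Ben Ovadia \cite{BO}. It assigns sizes to charts along an orbit by a greedy recursion, and records the orbit with a precision dictated by these sizes. Graph transforms then show that the record determines the orbit. These graph transforms require no upper bound on the expansion and no lower bound on the contraction. We follow the same scheme, but we assume no hyperbolicity and we need an explicit count of the records. No result of \cite{ALP} is used as a black box. The steps are:
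\begin{enumerate}[(1)]
\item Fix a small ball around each point of an orbit segment, and consider the orbits that stay in these balls.
\item For such an orbit, measure at each time the \emph{defect}, which is the amount by which the expansion of $m$--dimensional volume falls short of the largest possible one.
\item Show that graph transforms lose a factor controlled by the defect alone, and gain the gap between the $m$--th and $(m+1)$--st rates of expansion.
\item Choose sizes by a greedy recursion. The times at which it restarts cut the segment into \emph{windows}. Inside a window, the total gap is at most a multiple of the total defect.
\item Apply step (4) once for each $m$, from the largest to the smallest, to get nested windows.
\item Record the orbit at the two ends of each window, and show by induction on $m$ that the record determines the orbit up to a small error.
\item Conclude that the entropy hidden at small scales is at most linear in the defect, and apply the theorem of Boyle and Downarowicz \cite{BD}.
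\end{enumerate}
The nesting in step (5) is what makes the bound linear. If the gap is small, a window can be long compared with its defect, and we cannot pay for the fastest expansion during the whole window. We pay only for the slow directions and recover the fast ones from the endpoints. This requires control of the fast directions, which the shorter windows provide.

\subsection{Related literature}

\head{Symbolic extensions} Boyle and Downarowicz reduced their existence to a semicontinuity property of entropy \cite{BD}, see also \cite{Dow}. The strategy of bounding small scale entropy by the loss of Lyapunov exponents is due to Downarowicz and Maass \cite{DM} and Burguet \cite{Bur1,Bur2}. The statement of Proposition \ref{Prop-entropy}, and its application to high iterates, follow their model. Their estimates count monotone branches or reparametrize curves, in the spirit of Yomdin \cite{Yom}. This is the source of the restriction on the dimension, and also of better constants than ours.

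\head{Higher dimension} Symbolic extensions exist for diffeomorphisms away from homoclinic tangencies \cite{LVY}, and for $C^2$ partially hyperbolic diffeomorphisms with two-dimensional center \cite{BF}.

\head{Semicontinuity of entropy} Newhouse proved that entropy is upper semicontinuous for $C^\infty$ maps \cite{New}. For $C^{1+\alpha}$ diffeomorphisms in dimension at most three, Luo and Yang proved upper semicontinuity at the continuity points of the sum of the positive exponents \cite{LY}. Theorem \ref{Thm-usc} holds in every dimension and for non-invertible maps, but it involves each positive exponent separately.

\head{Decompositions of orbits} Our windows are related to Pliss times and to the neutral blocks of Buzzi, Crovisier and Sarig \cite{BCS}. The linear algebra in Section \ref{Sec-graph} is close in spirit to the avalanche principle of Goldstein and Schlag \cite{GS}.

\section{Preliminaries}

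\subsection{Singular values}

Let $B$ be a linear map between euclidean spaces of dimension $d$, with singular values $s_1(B)\geq\cdots\geq s_d(B)$. An \emph{$m$--plane} is a linear subspace of dimension $m$. We write $J(B|V)$ for the factor by which $B$ multiplies volume on an $m$--plane $V$, with $J(B|\{0\})=1$. Recall that
$$
\|{\wedge^m}B\|=s_1(B)\cdots s_m(B)=\max_{\dim V=m}J(B|V),\qquad |s_i(B)-s_i(B')|\leq\|B-B'\|.
$$

\head{The functions $\Phi_m$ and $\Phi$} Let
$$
\Phi_m(B)=\sum_{i=1}^m\log^+s_i(B)=\max_{0\leq i\leq m}\log\|{\wedge^i}B\|,\qquad \Phi(B)=\sum_{m=1}^d\Phi_m(B).
$$

The function $\Phi$ is continuous and nonnegative, and $\Phi(BB')\leq\Phi(B)+\Phi(B')$. By the subadditive ergodic theorem, the function in (\ref{def-Lambda}) satisfies
\begin{equation}\label{Lambda-limit}
\Lambda(\mu)=\lim_{N\to\infty}\Lambda_N(\mu)=\inf_N\Lambda_N(\mu),\quad\text{where }\ \Lambda_N(\mu)=\frac1N\int\Phi(df^N_x)\,d\mu(x).
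\end{equation}
If $\mu$ is ergodic, then $\frac1n\Phi(df^n_x)\to\Lambda(\mu)$ almost everywhere. Each $\Lambda_N$ is continuous, and $\Lambda$ is bounded and affine. When the map needs to be specified we write $\Lambda(f,\mu)$, so that $\Lambda(f^N,\mu)=N\Lambda(f,\mu)$.

\subsection{Entropy}

All measures are Borel probability measures. We use the Birkhoff and Shannon--McMillan--Breiman theorems, and the fact that entropy, entropy with respect to a finite partition, and $\Lambda$ are the averages of their values on ergodic components. We also need three published results.

\head{Local entropy \cite{BK}} Let $F$ be a continuous map of a compact metric space, and let $\mu$ be an ergodic non-atomic measure of finite entropy. Let $B_n(x,\ve)$ be the set of $x'$ with ${\rm dist}(F^jx,F^jx')\leq\ve$ for $0\leq j\leq n$. Then for $\mu$--a.e. $x$,
$$
\lim_{\ve\to0}\liminf_{n\to\infty}-\tfrac1n\log\mu(B_n(x,\ve))=h_\mu(F).
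$$

\head{Zero-dimensional extensions \cite{DH}} Every continuous surjection of a compact metric space has a principal extension $(Y,T)$, where $Y$ is a zero-dimensional compact metric space. Passing to the natural extension, we may take $T$ to be a homeomorphism.

\head{The symbolic extension theorem \cite[Theorem 5.5]{BD}} Let $T$ be a homeomorphism of a zero-dimensional compact metric space $Y$, with finite topological entropy. Let $\xi_0=\{Y\},\xi_1,\xi_2,\ldots$ be finite clopen partitions, each refining the previous one, with diameters tending to zero. Put $h_k(\nu)=h_\nu(T,\xi_k)$. Let $E$ be a bounded affine function on the $T$--invariant measures such that $E-h_k$ is nonnegative and upper semicontinuous for every $k$. Then $E=h^\varphi_{\rm ext}$ for some symbolic extension $\varphi$ of $(Y,T)$.

\section{Graph transforms}\label{Sec-graph}

This section concerns linear maps of $\R^d$, which need not be invertible.

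\head{Profile} A \emph{profile} is a sequence $\ell=(\ell_1,\ldots,\ell_d)$ with $\ell_1\geq\cdots\geq\ell_d\geq0$. We set $\ell_{d+1}=0$, $L_0=0$ and $L_m=\ell_1+\cdots+\ell_m$. A linear map $B$ is \emph{bounded by $\ell$} if $\|{\wedge^m}B\|\leq e^{L_m}$ for $1\leq m\leq d$.

\head{Defect} If $B$ is bounded by $\ell$, an $m$--plane $V$ has \emph{defect at most $\kappa$} for $B$ if $J(B|V)\geq e^{L_m-\kappa}$.

\medskip
Under composition, profiles add, and so do the defects of a plane and its successive images. A plane $V$ with finite defect is mapped isomorphically onto $V'=BV$. With respect to the splittings $V\oplus V^\perp$ and $V'\oplus V'^\perp$, we then have
$$
B=\begin{bmatrix}B_{11}&B_{12}\\0&B_{22}\end{bmatrix}.
$$

\begin{lemma}\label{Lemma-blocks}
Let $B$ be bounded by $\ell$, and let $V$ be an $m$--plane with defect at most $\kappa$, where $0\leq m\leq d$. Then $\|B_{22}\|\leq e^{\kappa+\ell_{m+1}}$. If $m\geq1$, then also
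$$
\|B_{11}^{-1}\|\leq e^{\kappa-\ell_m}\quad\text{and}\quad\|B_{11}^{-1}B_{12}\|\leq e^\kappa.
$$
\end{lemma}

\begin{proof}
Write $J=J(B|V)\geq e^{L_m-\kappa}$, and let $\omega$ be a unit $m$--vector of $V$. If $w\in V^\perp$ is a unit vector, then
$$
J\,|B_{22}w|=|{\wedge^{m+1}}B(\omega\wedge w)|\leq e^{L_{m+1}},
$$
which gives the first estimate. The smallest singular value of $B_{11}$ equals $J/\|{\wedge^{m-1}}B_{11}\|\geq e^{L_m-\kappa-L_{m-1}}$, which gives the second.

For the third, let $v=B_{11}^{-1}B_{12}w\in V$, and choose a unit $(m-1)$--vector $\omega'$ of $V$ with $v\wedge\omega'=|v|\omega$. The orthogonal projection onto $V'$ fixes $BV$ and sends $Bw$ to $Bv$. So it sends ${\wedge^m}B(w\wedge\omega')$ to ${\wedge^m}B(v\wedge\omega')$, whose norm is $|v|J$. Since $w\wedge\omega'$ has norm one, $|v|J\leq e^{L_m}$.
\end{proof}

The next lemma is the graph transform. The permitted size of the perturbation depends on the defect and not on $\|B\|$.

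\begin{lemma}\label{Lemma-graph}
Let $B$ be bounded by $\ell$, and let $V$ be an $m$--plane with defect at most $\kappa$, where $1\leq m\leq d$ and $\kappa\geq2d$. Put $g=\ell_m-\ell_{m+1}$. Let $G:V\to V^\perp$ and $\wt B:\R^d\to\R^d$ be linear maps such that
$$
\|G\|\leq q\quad\text{and}\quad\|\wt B-B\|\leq q,\qquad\text{where }q\leq e^{-3\kappa}.
$$
If $\wt V$ is the graph of $G$, then:
\begin{enumerate}[{\rm(1)}]
\item $\wt B\wt V$ is the graph of a linear map $G':V'\to V'^\perp$ with $\|G'\|\leq e^{3\kappa-g}q$.
\item $J(\wt B|\wt V)\geq e^{L_m-2\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\iota(v)=v+Gv$, so that $\|\iota\|\leq2$. Let $E_1,E_2$ be the components of $\wt B-B$ in $V'$ and $V'^\perp$. The components of $\wt B\iota$ in these two spaces are
$$
B_{11}({\rm Id}+H)\quad\text{and}\quad B_{22}G+E_2\iota,\qquad\text{where }H=B_{11}^{-1}B_{12}G+B_{11}^{-1}E_1\iota.
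$$
By Lemma \ref{Lemma-blocks}, $\|H\|\leq3e^\kappa q\leq3e^{-4}<\frac12$. Thus $\wt B\wt V$ is the graph of
$$
G'=(B_{22}G+E_2\iota)({\rm Id}+H)^{-1}B_{11}^{-1}.
$$
Using Lemma \ref{Lemma-blocks} again, together with $\ell_{m+1}\geq0$ and $\kappa\geq2$,
$$
\|G'\|\leq(e^{\kappa+\ell_{m+1}}+2)\,q\cdot2e^{\kappa-\ell_m}\leq3e^{2\kappa-g}q\leq e^{3\kappa-g}q.
$$
This proves (1). Orthogonal projections do not increase volume, so
$$
J(\wt B|\wt V)\geq\frac{|\det B_{11}|\,|\det({\rm Id}+H)|}{J(\iota|V)}\geq4^{-m}e^{L_m-\kappa}.
$$
Part (2) follows because $4^m\leq e^{2d}\leq e^\kappa$.
\end{proof}

We finish the section with a bound for a solution of a linear recursion in terms of its two endpoints. The $m$ fastest rates do not appear in it.

\begin{lemma}\label{Lemma-endpoints}
Let $a\leq b$ and $0\leq m\leq d$. Let $V_a,\ldots,V_b$ be $m$--planes. For $a\leq j<b$, let $B_j$ be bounded by a profile $\ell^j$, and assume that $B_jV_j=V_{j+1}$ and that $V_j$ has defect at most $\kappa_j$ for $B_j$. If $z_{j+1}=B_jz_j$ for $a\leq j<b$, then
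$$
\max_{a\leq j\leq b}|z_j|\leq3\exp\Big[\sum_{i=a}^{b-1}(\kappa_i+\ell^i_{m+1})\Big]\max\{|z_a|,|z_b|\}.
$$
\end{lemma}

\begin{proof}
Write $z_i=v_i+w_i$ with $v_i\in V_i$ and $w_i\in V_i^\perp$. Fix $j$, and put
$$
\kappa'=\sum_{a\leq i<j}\kappa_i,\qquad\kappa''=\sum_{j\leq i<b}\kappa_i,\qquad S=\sum_{a\leq i<b}\ell^i_{m+1}.
$$
Lemma \ref{Lemma-blocks}, applied to $B_{j-1}\cdots B_a$ and $V_a$, gives $|w_j|\leq e^{\kappa'+S}|z_a|$. If $m=0$ we are done. Otherwise, apply the same lemma to $P=B_{b-1}\cdots B_j$ and $V_j$. Since $v_b=P_{11}v_j+P_{12}w_j$, we get $|v_j|\leq e^{\kappa''}(|z_b|+|w_j|)$. Adding the two estimates concludes the proof.
\end{proof}

\section{Sizes and windows}\label{Sec-windows}

In this section we fix integers $n\geq1$ and $0\leq k\leq d$, profiles $\ell^0,\ldots,\ell^{n-1}$, and integers $\kappa_0,\ldots,\kappa_n\geq2d$. Intervals are intervals of integers. For $I=[a,b]\subset[0,n]$, let
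$$
K(I)=\sum_{j=a}^{b}\kappa_j,\qquad S_m(I)=\sum_{j=a}^{b-1}\ell^j_m.
$$
Note that $S_m(I)$ omits the transition from $b$ to $b+1$. Write $K=K([0,n])$ and $S=S_{k+1}([0,n])$.

We define partitions $\W_{k+1},\W_k,\ldots,\W_1$ of $[0,n]$ into intervals. The elements of $\W_m$ are the \emph{windows of level $m$}. Start with $\W_{k+1}=\{[0,n]\}$. Now let $1\leq m\leq k$, assume that $\W_{m+1}$ is defined, and let $I=[a,b]\in\W_{m+1}$. Put $g_j=\ell^j_m-\ell^j_{m+1}\geq0$.

\head{Sizes of level $m$} Define $q_j$ for $j\in I$ by the backward recursion
$$
q_b=e^{-3\kappa_b},\qquad q_j=e^{-3\kappa_j}\min\{1,e^{g_j}q_{j+1}\}\quad\text{for }a\leq j<b.
$$

\head{Windows of level $m$} Cut $I$ between $j$ and $j+1$ whenever $e^{g_j}q_{j+1}\geq1$. The intervals obtained, as $I$ ranges over $\W_{m+1}$, form $\W_m$.

\medskip
This recursion is the analogue of the greedy algorithm for the parameter $q^s$ in \cite{ALP}. Here the rate of recovery is the gap $g_j$, which varies with time and may vanish. The definition gives exactly what is needed to iterate Lemma \ref{Lemma-graph}:
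\begin{equation}\label{greedy}
q_j\leq e^{-3\kappa_j}\ \text{ for }j\in I,\qquad e^{3\kappa_j-g_j}q_j\leq q_{j+1}\ \text{ for }a\leq j<b.
\end{equation}

\begin{lemma}\label{Lemma-windows}
The following holds.
\begin{enumerate}[{\rm(1)}]
\item If $1\leq m\leq k$ and $I'\in\W_m$, then the sizes of level $m$ satisfy $q_j\geq e^{-3K(I')}$ for all $j\in I'$.
\item For $1\leq m\leq k+1$, we have $\sum_{I'\in\W_m}S_m(I')\leq S+3dK$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m\leq k$ and $I'=[a',b']\in\W_m$. By construction, $q_{b'}=e^{-3\kappa_{b'}}$ and $q_j=e^{-3\kappa_j+g_j}q_{j+1}$ for $a'\leq j<b'$. Since $g_j\geq0$, part (1) follows. Moreover,
$$
1\geq q_{a'}=\exp\big[-3K(I')+S_m(I')-S_{m+1}(I')\big],
$$
and so $S_m(I')\leq S_{m+1}(I')+3K(I')$. As $\W_m$ refines $\W_{m+1}$ and profiles are nonnegative, summing gives
$$
\sum_{I'\in\W_m}S_m(I')\leq\sum_{I\in\W_{m+1}}S_{m+1}(I)+3K.
$$
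At level $k+1$ the sum equals $S$, and there are $k\leq d$ further levels. This proves (2).
\end{proof}

\section{Coarse graining}

Let $\B$ be the closed unit ball of $\R^d$. In this section we fix $n\geq1$ and $C^1$ maps $F_0,\ldots,F_{n-1}:\B\to\R^d$ such that
\begin{equation}\label{Holder}
\|(dF_j)_y-(dF_j)_{y'}\|\leq|y-y'|^\alpha\quad\text{for all }y,y'\in\B.
\end{equation}
No bound on $\|dF_j\|$ is assumed. Define profiles by
$$
\ell^j_i=\log\big[1+s_i((dF_j)_0)\big],
$$
and let $L^j_m$ be their partial sums. Every linear map within distance $1$ of $(dF_j)_0$ is bounded by $\ell^j$. By (\ref{Holder}), this includes all derivatives of $F_j$ and all averages of such derivatives.

\head{Orbits} An \emph{orbit} is a sequence $\un y=(y_0,\ldots,y_n)$ in $\B$ with $y_{j+1}=F_j(y_j)$. The distance between two orbits is $\max_j|y_j-y_j'|$. We write $B_j(\un y)=(dF_j)_{y_j}$ and $B(\un y)=B_{n-1}(\un y)\cdots B_0(\un y)$.

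\head{Total defect} The \emph{total defect} of an orbit is
\begin{equation}\label{total-defect}
\mathcal D(\un y)=\sum_{m=1}^d\Big[\sum_{j=0}^{n-1}L^j_m-\Phi_m(B(\un y))\Big].
\end{equation}
Each of the $d$ brackets is nonnegative.

\begin{proposition}\label{Prop-count}
Let $D\geq0$ and $0<\ve\leq1$. The set of orbits with $\mathcal D(\un y)\leq D$ is a union of at most
$$
\ve^{-2d}\exp\big[C(D+3d(n+1))\big]
$$
sets of diameter at most $\ve$.
\end{proposition}

The rest of the section proves this proposition.

\subsection{Types}

\head{Type} Let $0\leq k\leq d$, and let $\un\kappa=(\kappa_0,\ldots,\kappa_n)$ be a sequence of integers $\geq2d$. An orbit $\un y$ has \emph{type} $(k,\un\kappa)$ if for each $1\leq m\leq k$ there are $m$--planes $V^m_0,\ldots,V^m_n$ such that, for all $j<n$, we have $B_j(\un y)V^m_j=V^m_{j+1}$ and $V^m_j$ has defect at most $\kappa_j$ for $B_j(\un y)$.

\medskip
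The planes for different values of $m$ need not be nested. Together with the profiles $\ell^j$, a type determines the numbers $K,S$ and the windows of Section \ref{Sec-windows}.

\begin{lemma}\label{Lemma-type}
Every orbit $\un y$ has a type with $K+S\leq\mathcal D(\un y)+3d(n+1)$.
\end{lemma}

\begin{proof}
Let $k$ be the number of singular values of $B(\un y)$ that are larger than $1$. For $1\leq m\leq k$, choose an $m$--plane $V^m_0$ with
$$
\log J(B(\un y)|V^m_0)=\log\|{\wedge^m}B(\un y)\|=\Phi_m(B(\un y)).
$$
Its successive images $V^m_j$ are $m$--planes. The numbers
$$
\delta^j_m=L^j_m-\log J(B_j(\un y)|V^m_j)
$$
are nonnegative, and their sum over $j$ is the $m$--th bracket in (\ref{total-defect}). Set $\kappa_j=2d+\lceil\sum_{m\leq k}\delta^j_m\rceil$ for $j<n$, and $\kappa_n=2d$. Then $\un y$ has type $(k,\un\kappa)$, and $K$ is at most $3d(n+1)$ plus the sum of the first $k$ brackets.

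If $k=d$, then $S=0$. If $k<d$, then $\Phi_{k+1}(B(\un y))=\log\|{\wedge^k}B(\un y)\|\leq\sum_jL^j_k$, so the $(k+1)$--st bracket is at least $\sum_j\ell^j_{k+1}=S$.
\end{proof}

\subsection{Codes}

Fix a type and $0<\ve\leq1$. Windows of different levels are regarded as distinct, even when they are equal as sets. Put $\ve_{k+1}=\ve$ and $\ve_m=1$ for $m\leq k$.

\head{Precision} The \emph{precision} of $I\in\W_m$ is
$$
p(I)=\ve_m\exp\big[-6K(I)/\alpha-S_m(I)\big].
$$

For $0<p\leq1$, a maximal $\frac p2$--separated subset of $\B$ has at most $(5/p)^d$ points. So for each window $I$ we can fix a partition of $\B$ into at most $(5/p(I))^d$ cells of diameter at most $p(I)$.

\head{Code} The \emph{code} of an orbit $\un y$ lists, for every window $I=[a,b]$ of every level, the cells of the partition of $I$ that contain $y_a$ and $y_b$.

\begin{lemma}\label{Lemma-codes}
The number of codes is at most $\ve^{-2d}\exp[40d^3(K+S)/\alpha]$.
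\end{lemma}

\begin{proof}
There are at most $\prod_I(5/p(I))^{2d}$ codes. We have $\log5\leq2\leq K(I)$, and there are $k+1\leq2d$ levels. By Lemma \ref{Lemma-windows}(2),
\begin{align*}
\sum_I\log\frac5{p(I)}&\leq\log\frac1\ve+\sum_{m=1}^{k+1}\sum_{I\in\W_m}\Big[\frac{7K(I)}\alpha+S_m(I)\Big]\\
&\leq\log\frac1\ve+2d\Big[\frac{7K}\alpha+S+3dK\Big]\leq\log\frac1\ve+\frac{20d^2(K+S)}\alpha .
\end{align*}
Multiplying by $2d$ gives the result.
\end{proof}

\subsection{Shadowing}

\begin{lemma}\label{Lemma-shadowing}
Two orbits of the given type that have the same code are at distance at most $\ve$.
\end{lemma}

\begin{proof}
Let $\un y,\un y'$ be the orbits, and let $V^m_j$ be the planes of $\un y$. Put $z_j=y_j'-y_j$, $B_j=B_j(\un y)$ and
$$
\wt B_j=\int_0^1(dF_j)_{y_j+tz_j}\,dt.
$$
Then $\wt B_j$ is bounded by $\ell^j$, and
\begin{equation}\label{secant}
z_{j+1}=\wt B_jz_j,\qquad\|\wt B_j-B_j\|\leq|z_j|^\alpha.
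\end{equation}

\head{Claim} If $1\leq m\leq k+1$ and $I\in\W_m$, then $|z_j|\leq\ve_me^{-3K(I)/\alpha}$ for all $j\in I$.

\medskip
The case $m=k+1$ implies the lemma. We prove the claim by induction on $m$. Let $0\leq m\leq k$ and, if $m\geq1$, assume the claim at level $m$. Fix $I=[a,b]\in\W_{m+1}$. We first construct $m$--planes $\wt V_a,\ldots,\wt V_b$ such that
\begin{equation}\label{planes}
\wt B_j\wt V_j=\wt V_{j+1}\ \text{ and $\wt V_j$ has defect at most $2\kappa_j$ for $\wt B_j$},\qquad a\leq j<b.
\end{equation}

If $m=0$, take $\wt V_j=\{0\}$. Suppose that $m\geq1$, and let $q_j$ be the sizes of level $m$. Each $j\in[a,b-1]$ lies in a window $I'\in\W_m$. By (\ref{secant}), the induction hypothesis and Lemma \ref{Lemma-windows}(1),
$$
\|\wt B_j-B_j\|\leq|z_j|^\alpha\leq e^{-3K(I')}\leq q_j.
$$
Set $\wt V_a=V^m_a$, which is the graph of the zero map. Suppose that $\wt V_j$ is the graph over $V^m_j$ of a linear map of norm at most $q_j$, and that $j<b$. By (\ref{greedy}), Lemma \ref{Lemma-graph} applies. It shows that $\wt V_j$ has defect at most $2\kappa_j$ for $\wt B_j$, and that $\wt V_{j+1}:=\wt B_j\wt V_j$ is the graph over $V^m_{j+1}$ of a linear map of norm at most $e^{3\kappa_j-g_j}q_j\leq q_{j+1}$. Induction on $j$ gives (\ref{planes}).

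The two orbits have the same code, so $|z_a|,|z_b|\leq p(I)$. Apply Lemma \ref{Lemma-endpoints} to the maps $\wt B_j$ and the planes $\wt V_j$. Since $3\leq e^{K(I)}$ and $\alpha\leq1$, for all $j\in I$ we get
$$
|z_j|\leq3e^{2K(I)+S_{m+1}(I)}p(I)\leq\ve_{m+1}e^{3K(I)-6K(I)/\alpha}\leq\ve_{m+1}e^{-3K(I)/\alpha}.
$$
This is the claim at level $m+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop-count}]
Let $D'=D+3d(n+1)$. By Lemma \ref{Lemma-type}, it suffices to consider the types with $K+S\leq D'$. The sequence $\un\kappa$ is determined by the set of its partial sums, which is a set of positive integers not exceeding $D'$. Hence there are at most $(d+1)2^{D'}\leq e^{2D'}$ such types. By Lemmas \ref{Lemma-codes} and \ref{Lemma-shadowing}, the orbits of each of these types split into at most $\ve^{-2d}\exp[40d^3D'/\alpha]$ sets of diameter at most $\ve$. Finally, $2+40d^3/\alpha\leq C$.
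\end{proof}

\section{Symbolic extensions}

\subsection{Entropy at small scales}

In the next statement the scale $\rho$ depends on the map, but the constants $C$ and $4d^2$ do not. This allows us to apply it to high iterates.

\begin{proposition}\label{Prop-entropy}
Let $(X,F)$ satisfy the standing assumption. There is $\rho>0$ with the following property. Let $\psi:(Y,T)\to(X,F)$ be a factor map, where $T$ is a continuous map of a compact metric space. Let $\xi$ be a finite Borel partition of $Y$ with ${\rm diam}\,\psi(A)\leq\rho$ for all $A\in\xi$. If $\nu$ is $T$--invariant and $\mu=\psi_*\nu$, then
\begin{equation}\label{main-inequality}
h_\mu(F)\leq h_\nu(T,\xi)+C\Big[\int\Phi(dF)\,d\mu-\Lambda(F,\mu)+4d^2\Big].
\end{equation}
\end{proposition}

\begin{proof}
We start by choosing charts. For $x\in X$, identify $T_xM$ isometrically with $\R^d$. The maps $G_x=\exp_{F(x)}^{-1}\circ F\circ\exp_x$ are defined on a ball of fixed radius. On this ball, the $\alpha$--H\"older constant of $dG_x$ is bounded uniformly in $x\in X$. Let $F_x(v)=\rho^{-1}G_x(\rho v)$ for $v\in\B$. This rescaling multiplies the H\"older constant of the derivative by $\rho^\alpha$. So we can fix $\rho\leq\frac12$ such that, for all $x\in X$:
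\begin{enumerate}[$\circ$]
\item $F_x$ is defined on $\B$ and satisfies (\ref{Holder}).
\item $\exp_x$ is injective on the closed ball of radius $\rho$, and on this ball its derivative and the inverse of its derivative have norm at most $\sqrt2$.
\end{enumerate}

Let $x,x'\in X$ satisfy ${\rm dist}(F^jx,F^jx')\leq\rho$ for $0\leq j\leq n$. Then the points $y_j=\rho^{-1}\exp_{F^jx}^{-1}(F^jx')$ form an orbit $\un y$ for the maps $F_j:=F_{F^jx}$. The singular values of $B(\un y)$ and $dF^n_{x'}$ agree up to a factor $2$. Also, $(dF_j)_0=dF_{F^jx}$ and $\log(1+s)\leq\log^+s+\log2$. The function $\Phi$ is a sum of $d(d+1)/2\leq d^2$ terms of the form $\log^+s_i$, and therefore
\begin{equation}\label{defect-manifold}
\mathcal D(\un y)\leq\sum_{j=0}^{n-1}\Phi(dF_{F^jx})-\Phi(dF^n_{x'})+d^2(n+1).
\end{equation}

Both sides of (\ref{main-inequality}) are averages over the ergodic components of $\nu$, so we may assume that $\nu$, and hence $\mu$, is ergodic. By (\ref{Lambda-limit}), the number $\Delta=\int\Phi(dF)\,d\mu-\Lambda(F,\mu)$ is nonnegative. So we may also assume that $h:=h_\mu(F)>0$, and then $\mu$ has no atoms. The entropy $h$ is finite because $F$ is Lipschitz on $X$.

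Fix $\gamma>0$. Let $\xi^{(n)}(\eta)$ be the atom of $\bigvee_{j=0}^nT^{-j}\xi$ that contains $\eta\in Y$. For $0<\ve\leq1$, let $Y_n$ be the set of $\eta\in Y$ such that, with $x=\psi(\eta)$:
\begin{enumerate}[(a)]
\item $\nu(\xi^{(n)}(\eta))\geq\exp[-n(h_\nu(T,\xi)+\gamma)]$.
\item $\sum_{j<n}\Phi(dF_{F^jx})\leq n(\int\Phi(dF)\,d\mu+\gamma)$.
\item $\Phi(dF^n_x)\geq n(\Lambda(F,\mu)-\gamma)$.
\item $\mu(B_n(x,\ve))\leq\exp[-n(h-\gamma)]$.
\end{enumerate}
By the Shannon--McMillan--Breiman theorem, the Birkhoff theorem, the subadditive ergodic theorem and the local entropy formula, we can fix $\ve$ such that $\nu(Y_n)\geq\frac12$ for all large $n$.

By (a), the set $Y_n$ meets at most $\exp[n(h_\nu(T,\xi)+\gamma)]$ atoms. Let $A$ be one of them, and choose $x\in\psi(A\cap Y_n)$. Every $x'\in\psi(A\cap Y_n)$ satisfies ${\rm dist}(F^jx,F^jx')\leq\rho$ for $0\leq j\leq n$, so it defines an orbit in the charts along $x$. By (\ref{defect-manifold}), (b) and (c), this orbit has total defect at most
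$$
D=n(\Delta+2\gamma)+d^2(n+1).
$$
Proposition \ref{Prop-count} splits these orbits into at most $\ve^{-2d}\exp[C(D+3d(n+1))]$ sets of diameter at most $\ve$. Distance $\ve$ in a chart gives distance at most $2\rho\ve\leq\ve$ in $M$. Thus $\psi(A\cap Y_n)$ is covered by at most this number of balls $B_n(x',\ve)$ with centers $x'\in\psi(Y_n)$.

As $A$ varies, these balls cover $\psi(Y_n)$, so their union has $\mu$--measure at least $\frac12$. By (d) and the inequality $d^2+3d\leq4d^2$,
$$
\tfrac12\leq e^{n(h_\nu(T,\xi)+\gamma)}\cdot\ve^{-2d}e^{C[n(\Delta+2\gamma)+4d^2(n+1)]}\cdot e^{-n(h-\gamma)}.
$$
Take logarithms, divide by $n$, and let $n\to\infty$ and then $\gamma\to0$. The result is (\ref{main-inequality}).
\end{proof}

\subsection{Proof of the main theorem}

Let $\psi:(Y,T)\to(X,f)$ be a principal extension, with $T$ a homeomorphism of a zero-dimensional compact metric space. It has finite topological entropy, because $f$ does. Choose partitions $\xi_k$ as in the symbolic extension theorem. For a $T$--invariant measure $\nu$, write
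$$
h(\nu)=h_\nu(T)=h_{\psi_*\nu}(f),\qquad h_k(\nu)=h_\nu(T,\xi_k).
$$
We regard $\Lambda$ and $\Lambda_N$ as functions of $\nu$ by composing them with $\psi_*$.

Fix $N\geq1$, and let $\rho$ be given by Proposition \ref{Prop-entropy} for $F=f^N$. Since $\psi$ is uniformly continuous, there is $j(N)$ such that for $j\geq j(N)$ the images of the atoms of $\xi_j$ have diameter at most $\rho$. Apply the proposition to $T^N$ and the partition $\bigvee_{i=0}^{N-1}T^{-i}\xi_j$. After dividing by $N$, we obtain
\begin{equation}\label{tail}
0\leq h-h_j\leq C\Big[\Lambda_N-\Lambda+\frac{4d^2}N\Big]\qquad\text{for all }j\geq j(N).
\end{equation}

Let $E=h+C\Lambda$. This function is bounded and affine, and $E\geq h_k$ for all $k$. It remains to show that $E-h_k$ is upper semicontinuous. Fix $k$. For $j\geq k$,
$$
(h_j-h_k)(\nu)=\inf_{n\geq1}\frac1nH_\nu\Big(\bigvee_{i<n}T^{-i}\xi_j\,\Big|\,\bigvee_{i<n}T^{-i}\xi_k\Big).
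$$
The partitions are clopen, so this is an infimum of continuous functions, hence upper semicontinuous. For each $N$, choose $j_N\geq\max\{k,N,j(N)\}$ and let
$$
U_N=(h_{j_N}-h_k)+C\Lambda_N+\frac{4d^2C}N.
$$
Each $U_N$ is upper semicontinuous, and $E-h_k\leq U_N$ by (\ref{tail}). Also $U_N\to E-h_k$ pointwise, by (\ref{Lambda-limit}) and because $h_j\to h$. Therefore $E-h_k=\inf_NU_N$ is upper semicontinuous.

The symbolic extension theorem gives a symbolic extension $\varphi:(\Sigma,\sigma)\to(Y,T)$ with $h^\varphi_{\rm ext}=E$. Let $\pi=\psi\circ\varphi$. Every $f$--invariant measure $\mu$ on $X$ lifts to $Y$, and $E(\nu)=h_\mu(f)+C\Lambda(\mu)$ for each lift $\nu$. Hence $h^\pi_{\rm ext}(\mu)=h_\mu(f)+C\Lambda(\mu)$, and Theorem \ref{Thm-main} is proved.\qed

\subsection{Applications}

Let $M$ be closed, and take $X=\bigcap_{n\geq0}f^n(M)$. This compact set satisfies $f(X)=X$ and carries every invariant measure. Let $\pi:\Sigma\to X$ be given by Theorem \ref{Thm-main}.

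\begin{proof}[Proof of Theorem \ref{Thm-existence}]
We have $\Lambda\leq\frac{d(d+1)}2R(f)\leq d^2R(f)$. By the variational principle, $h_{\rm top}(\sigma)=\sup_\mu h^\pi_{\rm ext}(\mu)\leq h_{\rm top}(f)+Cd^2R(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-usc}]
The invariant measures of a subshift form a compact set on which entropy is upper semicontinuous, and $\pi_*$ is continuous. So $h^\pi_{\rm ext}$ is upper semicontinuous, which is the first assertion. Under the hypothesis of the second assertion, $\Lambda(\mu_n)\to\Lambda(\mu)$, and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-principal}]
Use the notation of the proof of the main theorem. If $\Lambda$ is continuous, then $h-h_k=(E-h_k)-C\Lambda$ is upper semicontinuous for every $k$. So the symbolic extension theorem applies to the function $h$. It gives a principal symbolic extension of $(Y,T)$, and hence of $(X,f)$.
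\end{proof}

\end{document}
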